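\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\XD}{\mathfrak{X}_D}

\begin{document}
\title{Finite Simple Groups as Nonlinear Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct generating sets of bounded size in the alternating groups, and in the simple
classical groups of dimension $n\geq q^5$ over $\F_q$, whose Cayley graphs are expanders with
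respect to every finite-dimensional Hadamard space.
\end{abstract}

\section*{Introduction}

Let $(X,d)$ be a metric space. A family of Cayley graphs $\Cay(G;S)$ of bounded degree is a family
of \emph{expanders with respect to $X$} if there is a constant $K$ such that
\begin{equation}
\label{poincare}
\frac{1}{|G|^2}\sum_{g,h\in G} d(f(g),f(h))^2\leq
\frac{K^2}{|G|}\sum_{g\in G}\sum_{s\in S} d(f(g),f(gs))^2
\end{equation}
for every member of the family and every map $f\colon G\to X$. For $X=\R$ this is the usual notion.

Kassabov, Lubotzky and Nikolov~\cite{KLN} showed that the non-abelian finite simple groups can be
made into expanders in the usual sense, apart from the Suzuki groups, which were added
in~\cite{BGT}. The alternating case is Kassabov's theorem~\cite{Ksym}. These results are proved
through unitary representations, that is, through actions on Hilbert space. Here we replace Hilbert
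space by a \emph{Hadamard space}: a complete CAT(0) space. Its dimension, in the sense of
Kleiner~\cite{Kl}, is the supremum of the topological dimensions of its compact subsets. We do not
assume local compactness or any polyhedral structure.

Already in dimension two, (\ref{poincare}) is strictly stronger than a spectral gap. Following
Gromov, Kondo~\cite{Ko} showed that expanders of logarithmic girth embed with bounded distortion in
two-dimensional CAT(0) cones. Mendel and Naor~\cite{MN2} found a Hadamard space with respect to
which random regular graphs are not expanders, while certain zig-zag products are. Eskenazis, Mendel
and Naor~\cite[Question 19]{EMN} ask for one sequence of graphs which is an expander with respect to
all Hadamard spaces.

Our result is that for finite-dimensional targets the finite simple groups provide such a sequence.

\begin{theorem}
\label{main}
Let $\mathfrak G$ consist of the groups $\Alt(n)$ and $\Sym(n)$, together with the finite simple
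classical groups over $\F_q$ whose natural module has dimension $n\geq q^5$, for all prime powers $q$.
There are $k\in\N$ and generating sets $S_G$ of the groups $G\in\mathfrak G$, with $|S_G|\leq k$,
having the following property. For every $D\in\N$ there is $K=K(D)$ such that (\ref{poincare}) holds
for all the graphs $\Cay(G;S_G)$ and all Hadamard spaces $X$ of dimension at most $D$.
\end{theorem}

The generators do not depend on $D$. For each $q$, the family contains all but finitely many simple
groups of Lie type over $\F_q$.

Since the degree is bounded, (\ref{poincare}) shows that no infinite subfamily of these graphs embeds
coarsely in a finite-dimensional Hadamard space. There is also a purely combinatorial consequence.
Take a finite graph $Z$ of girth $g$ and give its edges length $2\pi/g$. The Euclidean cone over it
is a two-dimensional Hadamard space~\cite[II.3.14]{BH}, which contains a rescaled copy of the metric
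$\min(d_Z,g/2)$ with distortion at most $\pi/2$. So (\ref{poincare}) holds for all these metrics with
one absolute constant. In particular our Cayley graphs do not embed coarsely in any family of
graphs whose diameter is at most a constant times their girth.

The theorem falls short of a complete answer in two ways. It leaves the question of~\cite{EMN} open
for spaces of infinite dimension; the end of \S\ref{sec:mat} shows where the method stops. It also
does not treat groups of Lie type whose field is large compared with their rank.

\medskip

The proof uses neither property (T) nor estimates for characters of $\Sym(n)$. The dimension enters
once, in showing that the matrices of rank one expand in the additive group of matrices over a
finite field. This gives four generators of $\Sym(m)$, for suitable $m$, satisfying (\ref{poincare})
with the weak constant $m^{o(1)}$. Two iterations in wreath products then make the constant bounded.

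Several ideas are borrowed. That a sub-diffusive random walk forces a fixed point is due to
Gromov~\cite{Gr} and Izeki, Kondo and Nayatani~\cite{IKN}. Taking powers of a graph in a Hadamard
space by means of martingales is the spectral calculus of Mendel and Naor~\cite{MN1}. Alternating
this with a reduction of the degree is the scheme of~\cite{RVW} and~\cite{MN2}; the latter is the
closest earlier work. Storing many generators in one element of a wreath product, and recovering
them by commutators, comes from Rozenman, Shalev and Wigderson~\cite{RSW}. The use of bounded
products follows~\cite{KLN,Ksym}.

\medskip

In \S\ref{sec:geom} we translate the problem into one about isometric actions. Matrices are treated
in \S\ref{sec:mat} and direct powers in \S\ref{sec:powers}. In \S\ref{sec:rel} we prove a relative
form of the theorem, in which $\Sym(P)$ sits inside a much larger group. Section~\ref{sec:Lie}
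reduces the classical groups to the alternating groups, and \S\ref{sec:Alt}, which does not use
\S\ref{sec:Lie}, settles those.

\section{A geometric interpretation}
\label{sec:geom}

Fix $D\geq1$. Throughout, $C$ denotes an absolute constant and $K$ a constant depending only on $D$;
both may change from line to line. \emph{None of the groups or generating sets that we construct
depends on $D$.}

A random point $Y$ of a Hadamard space, taking finitely many values, has a barycenter $b(Y)$. This is
the point $z$ minimizing $\E\, d(z,Y)^2$, and the minimum is denoted $\Var Y$. We use three standard
inequalities~\cite{St}:
\begin{gather}
d(z,b(Y))^2+\Var Y\leq \E\, d(z,Y)^2, \label{var}\\
d(b(Y),b(Y'))\leq \E\, d(Y,Y')\quad\mbox{for every coupling of $Y$ and $Y'$}, \label{contr}\\
d(x_1,x_3)^2+d(x_2,x_4)^2\leq \textstyle\sum_{i \bmod 4} d(x_i,x_{i+1})^2. \label{quad}
\end{gather}

Let $\XD$ be the class of finite $\ell_2$-products of Hadamard spaces of dimension at most $D$. These
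are again Hadamard spaces, of arbitrarily large dimension. All groups below are finite and all
actions are isometric. For a subset $A$ of a group $G$ and a probability measure $\nu$ on $G$, put
$$
\delta_A(x)=\max_{a\in A}d(x,ax),\qquad e_\nu(x)=\big(\E_{g\sim\nu}\,d(x,gx)^2\big)^{1/2}.
$$
We say that $S\subseteq G$ \emph{controls $A$ with constant $\gamma$} if
$\delta_A(x)\leq\gamma\,\delta_S(x)$ for every action of $G$ on a space in $\XD$ and every point $x$.
Control by a measure $\nu$ is defined in the same way, with $e_\nu$ in place of $\delta_S$. A
\emph{list} of elements may have repetitions, and stands for the uniform measure on its entries.

\begin{proposition}
\label{interp}
If $S$ controls $G$ with constant $K$, then $S$ generates $G$ and (\ref{poincare}) holds for every
Hadamard space $X$ of dimension at most $D$.
\end{proposition}

\begin{proof}
The group acts on $X^G\in\XD$ by $(hf)(g)=f(gh)$, and the squared displacement of $f$ under $h$ is
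$\sum_g d(f(g),f(gh))^2$. This gives (\ref{poincare}). Applying it to the indicator function of
$\langle S\rangle$ shows that $S$ generates.
\end{proof}

The following rules will be used without comment. Control is transitive and is preserved by
homomorphisms. If $S$ controls $A_1,\ldots,A_c$ with constant $\gamma$, it controls $A_1\cdots A_c$
with constant $c\gamma$. If $S$ controls $A$ with constant $\gamma$, then $S\cup\{g\}$ controls
$gAg^{-1}$ with constant $\gamma+2$.

\begin{lemma}
\label{walk}
\begin{enumerate}
\item[(a)] Let $S$, with $|S|\leq k$, control $A$ with constant $\gamma$, and let $\ell\geq1$. Then
there is a list of $2(2k)^\ell$ words of length at most $\ell$ in $S\cup S^{-1}$ which controls $A$
with constant $2+\gamma\sqrt{2k/\ell}$.
\item[(b)] Let $\mu$ be a symmetric measure whose support generates $G$. Suppose that $G$ acts on a
Hadamard space and that $e_{\mu^{*n}}\leq\theta\sqrt n\,e_\mu$ everywhere, for some $n$ and some
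$\theta<1$. Then $\delta_G\leq\gamma\, e_\mu$, where $\gamma$ depends only on $n$ and $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be any symmetric measure, and let $g\sim\mu$ and $w_j\sim\mu^{*j}$ be independent. Put
$Bx=b(gx)$ and $v(x)^2=\Var(gx)$, and let $x'$ be the midpoint of $x$ and $Bx$. By symmetry, both
$d(Bx,gx)$ and $d(x,gBx)$ have $L^2$-norm $v(x)$. By (\ref{contr}), $d(x',gx')$ is at most their
average. Hence
\begin{equation}
\label{mid}
e_\mu(x')\leq v(x),\qquad v(Bx)\leq v(x).
\end{equation}
Applying (\ref{var}) conditionally on $w_j$ gives, for every $z$,
\begin{equation}
\label{step}
\E\, d(z,w_{j+1}x)^2\geq \E\, d(z,w_jBx)^2+v(x)^2.
\end{equation}
Write $a_j=e_{\mu^{*j}}(x)$.

(a) Pad $S$ with copies of $1$ to a list $s_1,\ldots,s_k$, and let $\mu$ be the list of all
$s_i^{\pm1}$. Then $\delta_S\leq\sqrt k\,e_\mu$. Iterating (\ref{step}) gives
$$
a_j^2\geq d(x,B^jx)^2+\sum_{i<j}v(B^ix)^2.
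$$
Let $\nu=\frac12(\mu^{*(\ell-1)}+\mu^{*\ell})$, which is a list of the required kind, and let
$y=(B^{\ell-1}x)'$. Then $d(x,y)\leq\frac12(a_{\ell-1}+a_\ell)\leq e_\nu(x)$. By (\ref{mid}),
$e_\mu(y)\leq a_\ell/\sqrt\ell\leq\sqrt{2/\ell}\,e_\nu(x)$. Now use
$\delta_A(x)\leq 2d(x,y)+\gamma\,\delta_S(y)$.

(b) Put $e=e_\mu(x)$ and $s=d(x,Bx)$. The triangle inequality gives $v(x)\geq e-s$ and
$\|d(x,w_jBx)\|_2\geq a_j-s$, as well as $a_j\leq je$. So (\ref{step}) yields
$a_{j+1}^2\geq a_j^2+e^2-2(j+1)es$, and therefore
$$
\theta^2ne^2\geq a_n^2\geq ne^2-n(n+1)es.
$$
Thus $s\geq ce$ with $c=(1-\theta^2)/(n+1)$. By (\ref{mid}) and (\ref{var}),
$e_\mu(x')^2\leq e^2-s^2\leq(1-c^2)e^2$, while $d(x,x')\leq e/2$. The sequence $x,x',x'',\ldots$
therefore converges to a $G$-fixed point at distance at most $e/c^2$ from $x$.
\end{proof}

\section{The case of $\Mat_{a\times b}(\F_q)$}
\label{sec:mat}

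The only property of dimension that we need is the form of Jung's theorem proved by Caprace and
Lytchak~\cite[Theorem 1.3]{CL}: in a Hadamard space of dimension at most $D$, every finite set of
diameter $\Delta$ lies in a closed ball of radius
$$
\sqrt{\frac{D}{2D+2}}\;\Delta.
$$
What matters is that the factor is smaller than $1/\sqrt2$.

\begin{theorem}
\label{rankone}
For all $a$, $b$ and $q$, the matrices of rank at most one control the additive group
$V=\Mat_{a\times b}(\F_q)$ with constant $K$.
\end{theorem}

\begin{proof}
Let $\mu$ be the law of $uw^T$, for independent uniform vectors $u\in\F_q^a$ and $w\in\F_q^b$. Let
$M\in V$ be uniform and let $R_1,R_2,\ldots\sim\mu$, all independent. Given a map $f$ from $V$ to a
Hadamard space of dimension at most $D$, put
$$
Z_j=d\big(f(M),f(M+R_1+\cdots+R_j)\big),\qquad a_j=\|Z_j\|_2 .
$$
We shall find $n$ and $\theta<1$, depending only on $D$, such that
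\begin{equation}
\label{subdiff}
a_n\leq\theta\sqrt n\,a_1 .
\end{equation}
This suffices. Indeed, if $V$ acts on a space in $\XD$, apply (\ref{subdiff}) to each component of an
orbit map and add the squares. The result is the hypothesis of Lemma~\ref{walk}(b).

The idea is that if (\ref{subdiff}) fails, then a few random vertices of the cube spanned by
$R_1,\ldots,R_n$ are mapped to a set which violates Jung's theorem.

\medskip
\emph{Step 1: the mean of $Z_j$.} Put $R=R_1+\cdots+R_j$. Apply (\ref{quad}) to the images of $M$,
$M+R$, $M+R+R_{j+1}$ and $M+R_{j+1}$, and take expectations. As $\mu$ is symmetric, this gives
$a_{j+1}^2\leq a_j^2+a_1^2$. Hence $\E Z_j\leq\sqrt j\,a_1$.

\medskip
\emph{Step 2: the variance of $Z_j$.} The Fourier coefficient of $\mu$ at the character given by a
matrix of rank $r$ is $q^{-r}$. So every real function $\varphi$ on a matrix space, of any size,
satisfies
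\begin{equation}
\label{scalar}
\Var\varphi(M)\leq\E\,\big(\varphi(M+R_1)-\varphi(M)\big)^2 .
\end{equation}
Write $R_1+\cdots+R_j=UW^T$, with $U\in\Mat_{a\times j}(\F_q)$ and $W\in\Mat_{b\times j}(\F_q)$
uniform. Then $Z_j$ is a function of the three independent matrices $M,U,W$. Its variance is at most
the sum of the expected variances in each matrix separately, and we bound these by (\ref{scalar}).

Adding an independent sample of $\mu$ to $M$ moves both endpoints, and changes $Z_j$ by at most $2a_1$
in $L^2$. Adding $uc^T$ to $U$, with $u\in\F_q^a$ and $c\in\F_q^j$ uniform, moves only the second
endpoint, by $u(Wc)^T$. The matrix $M+UW^T$ is uniform and independent of $(u,c,W)$. Given $c$, the
vector $Wc$ is either uniform or zero. So $Z_j$ changes by at most $a_1$ in $L^2$. The same holds for
$W$. Altogether
$$
\Var Z_j\leq 6a_1^2\qquad\mbox{for every } j.
$$

\emph{Step 3: sampling the cube.} Fix $M,R_1,\ldots,R_n$ for the moment. Let
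$Y=f(M+\sum\omega_iR_i)$, with $\omega$ uniform in $\{0,1\}^n$, and let $\sigma^2=\Var Y$. Let
$Y_1,\ldots,Y_N$ be independent copies of $Y$. Denote the diameter of this sample by $\Delta$ and its
barycenter by $\hat b$.

Replace $Y_1$ by a further independent copy, and let $\hat b'$ be the new barycenter. By
(\ref{contr}), $\|d(\hat b,\hat b')\|_2\leq2\sigma/N$. Since $\hat b'$ is independent of $Y_1$, we have
$\|d(\hat b',Y_1)\|_2\geq\sigma$. By symmetry and Jung's theorem,
$$
\Big(1-\frac2N\Big)^2\sigma^2\leq\E\, d(\hat b,Y_1)^2
=\E\,\frac1N\sum_{s=1}^N d(\hat b,Y_s)^2\leq\frac{D}{2D+2}\,\E\,\Delta^2 .
$$
The mean squared distance between the images of opposite vertices of the cube is at most
$4\sigma^2$. Averaging now over $M$ and the $R_i$ as well, we get
\begin{equation}
\label{cube}
\Big(1-\frac2N\Big)\frac{a_n}{2}\leq\sqrt{\frac{D}{2D+2}}\;\|\Delta\|_2 .
\end{equation}

\emph{Step 4: the diameter of the sample.} Two of the sampled vertices differ in $J$ coordinates,
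where $J$ is binomial with parameters $n$ and $1/2$. Given $J=j$, the distance between their images
has the law of $Z_j$. Also $\|\sqrt J-\sqrt{n/2}\|_2\leq1$. By Steps 1 and 2,
$$
d(Y_s,Y_t)\leq\sqrt{n/2}\,a_1+\xi_{st},\qquad\mbox{where }\ \|\xi_{st}\|_2\leq(1+\sqrt6)a_1 .
$$
There are fewer than $N^2/2$ pairs, so $\|\Delta\|_2\leq(\sqrt{n/2}+3N)a_1$. With (\ref{cube}) this
gives
$$
a_n\leq\Big(1-\frac2N\Big)^{-1}\sqrt{\frac{D}{D+1}}\,\big(\sqrt n+5N\big)\,a_1 .
$$
For $N=8(D+1)$ the product of the first two factors is less than $1$. Taking $n$ large proves
(\ref{subdiff}).
\end{proof}

Some hypothesis on the target is necessary here. The real filtrations of $\F_q^{a+b}$ form a Hadamard
space, in which the graphs of two matrices $M,M'$ lie at squared distance $2\rank(M-M')$. So
Theorem~\ref{rankone} fails if the dimension is unrestricted.

\section{Direct powers via wreath products}
\label{sec:powers}

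We first show that control by a measure passes to direct powers, with a loss that does not depend
on the exponent.

\begin{lemma}
\label{product}
Let $\nu$ control a subgroup $A\leq G$ with constant $\gamma$. Let $\tilde\nu$ be the average of $\nu$
and the point mass at $1$. Then $\tilde\nu^{\otimes r}$ controls $A^r\leq G^r$ with constant
$8(\gamma+1)$, for every $r$.
\end{lemma}

\begin{proof}
Let $g_i\sim\tilde\nu$ be independent, with $g_i$ in the $i$-th factor, and let $A_i$ be the copy of
$A$ in that factor. The map $B_iy=b(g_iy)$ is $1$-Lipschitz by (\ref{contr}), and it commutes with the
other factors. Put $x_0=x$, $x_i=B_ix_{i-1}$ and $v_i^2=\Var(g_ix_{i-1})$. Applying (\ref{var}) to
$g_1,g_2,\ldots$ in turn gives
$$
e^2:=\E\, d(x,g_r\cdots g_1x)^2\geq d(x,x_r)^2+\sum_i v_i^2 .
$$
By the definition of $\tilde\nu$, both $d(x_i,x_{i-1})^2$ and $\E_{g\sim\nu}\,d(x_i,gx_{i-1})^2$ are at
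most $2v_i^2$, where $g$ acts through the $i$-th factor. So
$\delta_{A_i}(x_{i-1})\leq\sqrt8\,\gamma v_i$, and
$$
\delta_{A_i}(x_r)\leq\delta_{A_i}(x_i)\leq\sqrt8\,(\gamma+1)v_i .
$$

If $g$ and $h$ are independent commuting random elements with symmetric laws, then (\ref{quad})
applied to $y,gy,ghy,hy$ gives $\E\, d(y,ghy)^2\leq\E\, d(y,gy)^2+\E\, d(y,hy)^2$. Hence a uniform
$a\in A^r$ satisfies $\E\, d(x_r,ax_r)^2\leq8(\gamma+1)^2e^2$. Every element of $A^r$ is a product of
two uniformly distributed elements. Therefore $\delta_{A^r}(x)\leq2e+2\sqrt8\,(\gamma+1)e$.
\end{proof}

Next we replace the measure $\tilde\nu^{\otimes r}$ by ten elements and a symmetric group. Call a list
in $G$ \emph{admissible} if there are $z_1,z_2\in G$ with $z_1^2=z_2^2=1$ such that every entry has the
form $c_1c_2c_3z_1^{i}z_2^{j}$, where the $c$'s are commutators in $G$.

\begin{proposition}
\label{table}
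Let an admissible list of length $L$ control $A\leq G$ with constant $\gamma$, and let $P\geq2L^2$.
There is a set $U\subseteq G^P$ of at most $10$ elements, depending only on the list and on $P$, such
that $U\cup\Sym(P)$ controls $A^P$ in $G\wr\Sym(P)$ with constant $C(\gamma+1)$.
\end{proposition}

\begin{proof}
Let the list be $\nu=(t_1,\ldots,t_L)$. Put $R=\lfloor P/2L\rfloor\geq L$, and fix a set $\Omega$ of
$RL$ coordinates, so that $P/4\leq|\Omega|\leq P/2$. Let $\tau\in G^P$ be supported on $\Omega$, with
$R$ coordinates assigned to each $t_l$. By admissibility,
$$
\tau=[\alpha_1,\beta_1][\alpha_2,\beta_2][\alpha_3,\beta_3]\,z_1^{I_1}z_2^{I_2},
$$
where all the factors are supported on $\Omega$, and $z^I$ denotes the element equal to $z$ on $I$ and
to $1$ elsewhere. Let $U$ consist of the $\alpha_i$, the $\beta_i$, and the elements $z_j^\Omega$ and
$z_j^{\{p\}}$, for $j=1,2$ and one coordinate $p$.

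For every $I\subseteq\Omega$, the restriction $\tau|_I$ is a word of bounded length in $U\cup\Sym(P)$.
To see this, let $\sigma$ fix $I$ pointwise and move $\Omega\setminus I$ out of $\Omega$. Then
$[\alpha_i,\sigma\beta_i\sigma^{-1}]=[\alpha_i,\beta_i]|_I$. Moreover, for $I'\subseteq\Omega$ of even
size, $z_j^{I'}$ is a product of two conjugates of $z_j^\Omega$ by permutations. For odd size we also
use one conjugate of $z_j^{\{p\}}$.

Now sample $g\sim\tilde\nu^{\otimes\Omega}$ as follows: choose a uniform index $l$ at each coordinate,
and then replace each entry $t_l$ by $1$ with probability $1/2$. If the index $l$ is chosen $N_l$
times, then $g$ is a product of $\lceil\max_lN_l/R\rceil$ permuted restrictions of $\tau$. Each $N_l$
has mean $R$ and variance at most $R$, so
$$
\|\max_lN_l\|_2\leq R+\sqrt{LR}\leq2R.
$$
It follows that $e_{\tilde\nu^{\otimes\Omega}}\leq C\,\delta_{U\cup\Sym(P)}$. By Lemma~\ref{product},
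$A^\Omega$ is controlled with constant $C(\gamma+1)$. Finally, $A^P$ is a product of four conjugates of
$A^\Omega$ by permutations.
\end{proof}

\begin{lemma}
\label{adm}
Every list in $\Sym(m)\wr\Sym(w)$, with $m\geq2$ and $w\geq1$, is admissible.
\end{lemma}

\begin{proof}
Every even permutation is a commutator in the symmetric group~\cite{Ore}. Let $z_1$ be a transposition
in one factor of the base group. Let $z_2$ be a transposition in $\Sym(w)$, or $1$ if $w=1$. After
multiplying by these, we are left with an element $h\sigma$ in which $\sigma\in\Sym(w)$ is even and the
product of the entries of $h\in\Sym(m)^w$ is even. The commutators of base elements with a fixed
$w$-cycle are exactly the base elements whose entries, in cyclic order, have product $1$. So $h$ is
$(h_0,1,\ldots,1)$ times such a commutator, with $h_0$ even.
\end{proof}

\section{$\Sym(P)$ inside a larger group}
\label{sec:rel}

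Theorem~\ref{rankone} gives a weak estimate for the symmetric groups.

\begin{proposition}
\label{weak}
For $t\geq3$ and $m=2^{t^2}$, there are four elements which control $\Sym(m)$ with constant $K^t$.
\end{proposition}

We recall the row--column decomposition, a consequence of K\"onig's edge colouring theorem: every
permutation of a rectangular array is a product of three, which preserve respectively each column,
each row and each column.

\begin{proof}
Identify the $m$ points with $\Sigma^t$, where $|\Sigma|=s=2^t$. Let $H_i$ be the group of
permutations which change only the $i$-th coordinate. The row--column decomposition and induction
give
$$
\Sym(\Sigma^t)=H_1H_2\cdots H_t\cdots H_2H_1 .
$$
Three of our generators are the cyclic shift of the coordinates, and a transposition $z$ and an
$s$-cycle which generate $\Sym(\Sigma)$ on the first coordinate. Every element of the coordinatewise
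group $\Sym(\Sigma)^t$ is a word of length at most $Cts^2$ in them.

Let $N\leq H_1$ consist of the permutations which apply $z$ or $1$ to the first coordinate, according
to an arbitrary function of the other coordinates. Every permutation of $\Sigma$ is a subproduct of one
fixed sequence of at most $s^2$ transpositions. So $H_1$ is a product of at most $s^2$ conjugates of
$N$ by elements of $\Sym(\Sigma)$. It remains to control $N$ with constant $K^t$.

We have $N\cong(\F_2^\Sigma)^{\otimes(t-1)}$. By Theorem~\ref{rankone}, a group $\F_2^\Sigma\otimes V$ is
controlled by the union of its subgroups $u\otimes V$. By induction, the pure tensors control $N$ with
constant $K^{t-2}$.

Put $h=s/2-1$, which is odd. A vector in $\F_2^\Sigma$ of even weight at most $s-2$ is a sum of two
vectors of weight $h$. Hence every vector is a sum of at most four. So every pure tensor is a sum of
at most $4^{t-1}$ pure tensors whose factors all have weight $h$. These are all conjugate under
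$\Sym(\Sigma)^t$, and we take one of them as the fourth generator.
\end{proof}

The constant $K^t$ is far smaller than $\sqrt{\log|\Sym(m)|}$. This makes it profitable to apply
Lemma~\ref{walk}(a) and then reduce the number of generators again.

\begin{proposition}
\label{relative}
For every $P$ there is a finite group $\Gamma\geq\Sym(P)$, and a set of at most $6$ elements of
$\Gamma$ which controls $\Sym(P)$ with constant $K$.
\end{proposition}

\begin{proof}
We first describe one step, depending on a parameter $t\geq3$. Suppose that at most six elements of a
group $\Gamma\geq\Sym(P)$ control $\Sym(P)$ with constant $\gamma$. Let $m=2^{t^2}$, and let
$T\subseteq\Gamma$ be the set of words of length at most $m/8$ in these elements and their inverses.
By Lemma~\ref{walk}(a), $T$ controls $\Sym(P)$ with constant $2+10\gamma/\sqrt m$. Also
$|T|\leq13^{m/8}\leq(m/2)!$.

Embed $\Gamma$ by even permutations in a symmetric group $G$, so that each $g\in T$ is a commutator
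$[a_g,b_g]$ in $G$. Let $Q=\Sym(m)$, and let $Q_1,Q_2\leq Q$ be the symmetric groups of two
complementary halves. Form the regular wreath product $\Gamma'=G^Q\rtimes Q$, and identify $G$ with the
factor at $1\in Q$. Choose $\alpha\in G^Q$ supported on $Q_1$ and having every $a_g$ among its entries.
Choose $\beta$ supported on $Q_2$ and having every $b_g$ among its entries.

Conjugation by $Q_i$ preserves the set of coordinates $Q_i$ and is transitive on it. Since
$Q_1\cap Q_2=\{1\}$, each $g\in T$ can be written as
$$
g=[q_1\alpha q_1^{-1},\,q_2\beta q_2^{-1}]\qquad\mbox{with } q_i\in Q_i .
$$
So $\alpha$, $\beta$ and the four elements of Proposition~\ref{weak} control $T$ with constant $K^t$.
These six elements of $\Gamma'$ therefore control $\Sym(P)$ with constant
$$
2K^t+\eta_t\gamma,\qquad\mbox{where }\ \eta_t=10K^t2^{-t^2/2}.
$$

Choose $j\geq3$ with $2^j\geq P!$. Start from $\Gamma=\Sym(P)$ and any generating pair, for which
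$\gamma\leq2^j$. Perform the steps $t=j,j-1,\ldots,3$, in this order. The final constant is at most
$$
\sum_{t=3}^j2K^t\,\eta_3\cdots\eta_{t-1}+2^j\eta_3\cdots\eta_j .
$$
Since $\eta_t\to0$, this is bounded in terms of $D$ alone.
\end{proof}

The decreasing order of the parameters is what lets one construction serve every $D$. For a given $D$,
only a bounded number of steps at the end fail to contract.

\section{Classical groups}
\label{sec:Lie}

In this section we assume Theorem~\ref{alt} below: a bounded number of elements control $\Alt(P)$ with
constant $K$. We deduce the same for the classical groups in $\mathfrak G$, using two known results
on bounded products.

\begin{enumerate}
\item (\cite{Kuniv}; see also~\cite[\S4]{KLN}.) Let $P=\lfloor d/3\rfloor\geq1$. Then $\SL_d(\F_q)$ is a
product of at most $C$ copies of $\SL_{3P}(\F_q)$. The latter is a product of at most $C$ block
elementary subgroups $E_{ij}(\Mat_P(\F_q))$, $1\leq i\neq j\leq3$.

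\item (Nikolov~\cite{Ni}; see also~\cite[\S5]{KLN}.) A simple classical group over $\F_q$, of large
dimension $n$, is a product of at most $C$ conjugates of a central quotient of $\SL_d(\F_{q'})$. This
subgroup comes from a Levi factor of type $A$, with $d\geq n/2-1$ and $q'\in\{q,q^2\}$.
\end{enumerate}

\begin{proposition}
\label{SL}
If $P-2\geq2q^2$, then at most $C$ elements control $\SL_{3P}(\F_q)$ with constant $K$.
\end{proposition}

\begin{proof}
Let the group act on $\F_q^3\otimes\F_q^P$. We begin with a bounded set controlling $\Alt(P)$, which
permutes the basis of the second factor. Embed $\Sym(P-2)$ in $\Alt(P)$ by letting the odd permutations
also exchange the last two points.

Let $G\leq\SL_3(\F_q)$ be the upper unitriangular group and let $A$ be its center. The list of the $q$
elements of $A$ consists of commutators, and it controls $A$ with constant $2$. By
Proposition~\ref{table}, ten further elements give control of $A^{P-2}$, and hence of $A^P$. This is
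the group of all $E_{13}(\operatorname{diag}u)$ with $u\in\F_q^P$.

Adjoin the $24$ signed permutation matrices of determinant one on the factor $\F_q^3$. Now all the
elements $E_{ij}(\operatorname{diag}u)$ are controlled. Adjoin also $E_{23}(J)$, where $J$ is the
all-ones matrix. Since
$$
\big[\,[E_{12}(\operatorname{diag}u),E_{23}(J)],\,E_{32}(\operatorname{diag}w)\big]=E_{12}(uw^T),
$$
Theorem~\ref{rankone} gives control of $E_{12}(\Mat_P(\F_q))$. The other block elementary subgroups are
conjugate to this one by signed permutations, and the first result above finishes the proof.
\end{proof}

If $n\geq q^5$, then $2q'^2\leq2n^{4/5}$. So Proposition~\ref{SL} applies to $q'$ and
$P=\lfloor d/3\rfloor$ once $n$ exceeds an absolute constant. The two bounded product results then give
at most $C$ elements controlling the classical group with constant $K$. Only finitely many classical
groups in $\mathfrak G$ remain, and for those any generating set will do. By Proposition~\ref{interp},
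Theorem~\ref{main} now follows from Theorem~\ref{alt}.

\section{The alternating groups}
\label{sec:Alt}

It remains to prove the central case.

\begin{theorem}
\label{alt}
Each of the groups $\Sym(n)$ and $\Alt(n)$ is controlled, with constant $K$, by a set of at most $C$ of
its elements. This set does not depend on $D$.
\end{theorem}

Proposition~\ref{relative} gives no useful bound on the size of $\Gamma$. We use it, for small $P$
only, to get a relative statement in which the larger group acts on few additional points.

\begin{proposition}
\label{small}
For $m=2^{t^2}$ and $t\to\infty$, there are $w=m^{o(1)}$ and a set $S\subseteq\Sym(m)\wr\Sym(w)$ with
$|S|\leq17$ which controls the diagonal copy of $\Sym(m)$ with constant $K$. Moreover, a list of $17w$
elements of $\Sym(m)$ controls $\Sym(m)$ with constant $K$.
\end{proposition}

\begin{proof}
Again we describe one step, now depending on a parameter $\ell$. Suppose that at most $17$ elements of
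$G=\Sym(m)\wr\Sym(w)$ control the diagonal subgroup $A\cong\Sym(m)$ with constant $\gamma$. By
Lemma~\ref{walk}(a), a list of length $L=2\cdot34^\ell$ controls $A$ with constant
$2+6\gamma/\sqrt\ell$. It is admissible by Lemma~\ref{adm}. Put $P=2L^2$. Take $U\subseteq G^P$ from
Proposition~\ref{table}, and take $\Gamma\geq\Sym(P)$ with its six elements from
Proposition~\ref{relative}.

Write $[m]=\{1,\ldots,m\}$ and consider the set
$$
[m]\times[w]\times[P]\times\Gamma .
$$
The group $G\wr\Sym(P)$ acts on the first three coordinates, and $\Gamma$ acts on the last by left
multiplication. Write the elements of $\Gamma$ as $\sigma y$, with $\sigma\in\Sym(P)$ and $y$ in a fixed
transversal. Define a permutation $v$ of the last two coordinates by
$v(p,\sigma y)=(\sigma p,\sigma y)$. For $\lambda\in\Sym(P)\leq\Gamma$ we have
$$
v\lambda v^{-1}\lambda^{-1}\colon\ (p,g)\mapsto(\lambda p,g).
$$
So $v$ and the six elements control the top group of $G\wr\Sym(P)$ with constant $K$. Together with $U$
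they control $A^P$, and in particular its diagonal, with constant
\begin{equation}
\label{reset}
K(1+\gamma/\sqrt\ell).
\end{equation}
These at most $17$ permutations lie in $\Sym(m)\wr\Sym(wW(\ell))$, where $W(\ell)=P|\Gamma|$ depends
only on $\ell$. This completes the step.

Let $\ell_i$ be the largest $\ell\leq i$ with $W(\ell)\leq\max(i,W(1))$. Then $\ell_i\to\infty$. Start
from $w=1$ and the set of Proposition~\ref{weak}. With $r=\lceil t^{3/2}\rceil$, perform the steps
$\ell_r,\ell_{r-1},\ldots,\ell_1$. At the end $w\leq\max(r,W(1))^r$, so
$$
\log w=O(t^{3/2}\log t)=o(\log m).
$$
Put $\eta_i=K/\sqrt{\ell_i}$, with $K$ as in (\ref{reset}). Since $\eta_i\to0$, there is $K'=K'(D)$ such
that $\eta_1\cdots\eta_j\leq K'2^{-j}$ for all $j\geq0$. The final constant is therefore at most
$2KK'+K'2^{-r}K^t$, which is bounded independently of $t$.

For the last assertion, pad $S$ to $17$ elements and write each as $(s_1,\ldots,s_w)\sigma$. Let $\nu$
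be the list of all the entries $s_i$. If $\Sym(m)$ acts on $X\in\XD$, then the wreath product acts on
$X^w\in\XD$. At the point $(x,\ldots,x)$ the first assertion gives
$$
w\,\delta_{\Sym(m)}(x)^2\leq K^2\sum_{s\in S}\sum_{i=1}^w d(x,s_ix)^2=17wK^2e_\nu(x)^2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alt}]
We may assume that $n$ exceeds an absolute constant. Let $m$ be the largest number of the form $2^{t^2}$
with $m\leq n^{2/3}$. Then $m=n^{2/3-o(1)}$. Take $w=n^{o(1)}$ and $S$ from Proposition~\ref{small}, and
put
$$
c=w\lfloor n/(mw)\rfloor,\qquad a=\lceil m/c\rceil,\qquad P=\lfloor m/a\rfloor .
$$
Then $n/2\leq mc\leq n$ and $c/4\leq P\leq c$. In particular $P=n^{1/3+o(1)}$, so that
$$
2(17w)^2\leq P\leq m,\qquad mP\geq n/8 .
$$

\emph{A large direct power.} Let $S$ act simultaneously on $c/w$ disjoint copies of $[m]\times[w]$
inside $[n]$. It controls a copy of $\Sym(m)$ which acts diagonally on $c$ copies of $[m]$. Embed
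$\Sym(P)$ in $\Sym(m)$ so that it acts diagonally on $a$ copies of $[P]$. Then $S$ controls a copy of
$\Sym(P)$ which permutes the columns of an array with $P$ columns and $ac\geq m$ rows.

Let $H=\Sym(m)^P$ act on the first $m$ rows, with one factor for each column. This realizes
$\Sym(m)\wr\Sym(P)$ inside $\Sym(n)$, with its top group controlled by $S$. Apply
Proposition~\ref{table} to the list of length $17w$ from Proposition~\ref{small}, which is admissible by
Lemma~\ref{adm}. We find that $S$ and ten further elements control $H$ with constant $K$.

\medskip
\emph{Bounded products.} The group $H$ is the column group of the array $[m]\times[P]$. It contains the
direct product of $P\lfloor m/P\rfloor\geq m/2$ symmetric groups on disjoint sets of size $P$. So the
row group $\Sym(P)^m$ lies in a product of two conjugates of $H$. By the row--column decomposition,
$\Sym(mP)$ is a product of four conjugates of $H$.

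Next, if $|B\setminus A|\leq|A\cap B|$, then
\begin{equation}
\label{ABA}
\Sym(A\cup B)=\Sym(A)\,\Sym(B)\,\Sym(A).
\end{equation}
Indeed, given $g$, let $Z=g^{-1}(B\setminus A)$. Choose $g_1\in\Sym(A)$ moving $Z\cap A$ into $A\cap B$.
Choose $g_2\in\Sym(B)$ such that $g_2g_1$ agrees with $g$ on $Z$. Then $g(g_2g_1)^{-1}\in\Sym(A)$.

Each use of (\ref{ABA}) allows us to increase the degree by half, up to rounding. Since $mP\geq n/8$,
the group $\Sym(n)$ is a product of at most $C$ conjugates of $H$. Adjoining the conjugating elements
proves the theorem for $\Sym(n)$.

Finally, embed $\Sym(n-2)$ in $\Alt(n)$ as in \S\ref{sec:Lie}. Then a bounded subset of $\Alt(n)$
controls $\Alt(A)$, for a set $A$ of $n-2$ points. Let $B$ be another such set, with $A\cup B=[n]$. In
the proof of (\ref{ABA}) we now have $|Z|=2$, so $g_1$ and $g_2$ can be chosen even. Hence
$\Alt(n)=\Alt(A)\Alt(B)\Alt(A)$, and one more generator, conjugating $\Alt(A)$ to $\Alt(B)$, completes
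the proof.
\end{proof}

\end{document}
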